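\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\OCat}{\mathcal{O}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Hk}{\mathcal{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Ts}{\mathsf{T}}
\newcommand{\Ss}{\mathsf{S}}
\newcommand{\Br}{\mathsf{Br}}
\newcommand{\Alc}{\mathfrak{A}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\rad}{\operatorname{rad}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}
\title[Koszulity for Cherednik categories $\mathcal{O}$]{Koszulity and characters for categories $\mathcal{O}$ over rational Cherednik algebras of Weyl groups}
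\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the category $\mathcal{O}$ over the rational Cherednik algebra of an arbitrary Weyl group is standard Koszul for every value of the parameters. For equal parameters we compute the graded multiplicities of simple objects in standard ones, and hence the characters of all simple objects, by a wall-crossing recursion whose only input is the character theory of the Weyl group. In the exceptional types there is no symplectic resolution to work with. We obtain the grading from Frobenius weights on the fundamental group of an elliptic configuration space, and move it to the category $\mathcal{O}$ through characteristic $p$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The subject of this paper is Kazhdan--Lusztig theory for categories $\OCat$ in a situation where no symplectic resolution is available.

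Braden, Licata, Proudfoot and Webster, \cite{BLPW}, attached a highest weight category $\OCat$ to a quantized conical symplectic resolution with a suitable torus action, and conjectured that it is Koszul. Losev, \cite{L1}, identified the long wall-crossing functor with the Ringel duality and compared the standard objects with stable envelopes. In \cite{L2} he realized $\OCat$ as a subquotient of a modular category attached to an alcove, and reduced the Koszulity of the former to that of the latter. These works suggest that the multiplicities in $\OCat$ can be read off from the way the standard objects change across walls.

Now let $W$ be a Weyl group with reflection representation $\h$, and set $V:=\h\oplus\h^*$. The quantizations of $V/W$ are the spherical subalgebras of the rational Cherednik algebras $H_c$. The algebra $H_c$ has a highest weight category $\OCat_c$ with simple objects indexed by $\operatorname{Irr}(W)$, \cite{GGOR}. One would like to know the characters of these objects and whether $\OCat_c$ is Koszul, see \cite{R}. In types $A$ and $B$ both problems are solved, \cite{RSVV,L4,W1}, by means of categorical Kac--Moody actions. These are also the only types in which $V/W$ has a symplectic resolution, \cite{GK}. In the exceptional types many multiplicities have been found case by case, see \cite{N}. As far as we know, neither Koszulity nor a general rule for the multiplicities was available there.

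We show, Theorem \ref{Thm:Koszul}, that $\OCat_c$ is standard Koszul for all Weyl groups and all complex parameters. In particular, all Iwahori--Hecke algebras of Weyl groups over $\C$ get gradings. We also prove that, in large characteristic, the completion of $H_c$ at the zero $p$-character is the completion of a Koszul algebra, Theorem \ref{Thm:modular}. This is an analog of a theorem of Bezrukavnikov and Mirkovi\'c, \cite{BM}, on semisimple Lie algebras.

Our last result, Theorem \ref{Thm:char}, determines the graded decomposition matrices for equal parameters, and so for all parameters in types $E_6,E_7,E_8$. One starts from an explicit Molien matrix at $c=0$ and changes it by a simple rule each time $c$ passes a wall.

Let us outline the proof. In characteristic $p$ we identify the completion of $H_c$ with the endomorphism algebra of an explicit module on the formal neighborhood of $0$ in $V/W$. Up to multiplicities of summands, only finitely many such modules occur as $p$ and $c$ vary. Over $\C$ the same modules describe a completion of the double affine Hecke algebra at a $p$th root of unity. That algebra is a quotient of the group algebra of the fundamental group of an algebraic variety. So its finite dimensional modules are local systems, and the extensions between the simple ones are pure of weight one. This gives a grading, which we bring back to characteristic $p$ and then to $\OCat_c$.

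Several ingredients have predecessors. The passage from the modular category to $\OCat_c$ follows the strategy of \cite{L2}. The comparison of characteristic $p$ with a root of unity is modelled on \cite{AJS}. Our description of the completions is a variant of Lusztig's reduction, \cite{Lu}, and is close to Webster's treatment of Coulomb branches, \cite{W2}. For weights on completions of fundamental groups, see \cite{Pr}. The argument deducing Koszulity from positivity and Serre duality is Kaledin's, \cite[Section 5.5]{BM}.

We use the root lattice in an essential way and say nothing about reflection groups other than Weyl groups. The recursion is proved only for equal parameters.

Section \ref{S_O} contains the definitions and the precise statements. Section \ref{S_quasi} describes the completions, and Section \ref{S_weights} constructs the grading. We prove Koszulity in Section \ref{S_Koszul} and the recursion in Section \ref{S_char}. The appendix contains an example.

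\section{Categories $\OCat$ and gradings}\label{S_O}
\subsection{Rational Cherednik algebras}
We assume that $W$ is irreducible of rank $n$. Theorems \ref{Thm:Koszul} and \ref{Thm:modular} for a reducible group follow by taking tensor products. The base field $\K$ is either $\C$ or $\F:=\overline{\F}_p$, where $p$ does not divide $|W|$.

Let $c$ be a $W$-invariant function on the roots. The algebra $H_c$ is generated by $W$, $x\in\h^*$ and $y\in\h$. The group acts on $\h,\h^*$ in the usual way, the $x$'s commute, the $y$'s commute, and
$$[y,x]=\langle y,x\rangle-\sum_{\alpha>0}c_\alpha\langle y,\alpha\rangle\langle\alpha^\vee,x\rangle s_\alpha.$$
We write the PBW decomposition as $H_c=\K[x]\otimes\K W\otimes\K[y]$. The torus $T=\K^\times$ acts on $H_c$ so that $x,w,y$ have {\it weights} $1,0,-1$. The word ``degree'' is reserved for another grading.

For $\tau\in\operatorname{Irr}(W)$ we have the Verma modules $\Delta(\tau)=\K[x]\otimes\tau$ and $\Delta^-(\tau)=\K[y]\otimes\tau$. Over $\C$, the category $\OCat_c$ consists of the finitely generated modules on which $\h$ acts locally nilpotently. Its standard objects are the $\Delta(\tau)$, and we write $\nabla(\tau), L(\tau)$ for the costandard and simple ones. The weight grading is inner. It is given by the Euler element $h$, which acts on $\tau\subset\Delta(\tau)$ by $\frac n2-\sum_{\alpha>0}c_\alpha s_\alpha$.

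Over $\F$, the algebra $H_c$ is free of finite rank over the central subalgebra $\F[x^p]^W\otimes\F[y^p]^W$, see \cite{BC}. Let $\hat H_c$ be its completion at the augmentation ideal of this subalgebra. It is Cohen--Macaulay and has finite global dimension.

\subsection{Tight gradings}
Let $A$ be a complete semilocal algebra with $\dim A/\rad^2A<\infty$. A {\it tight grading} on $A$ is a multiplicative decomposition $A=\prod_{j\geqslant0}A_j$ such that $\rad^iA=\prod_{j\geqslant i}A_j$. Any two tight gradings are conjugate, since each of them identifies $A$ with the completion of $\operatorname{gr}_{\rad}A$.

\begin{Lem}\label{Lem:commute}
If $A$ has a tight grading and a torus acts on $A$ pro-rationally, then there is a tight grading stable under that torus.
\end{Lem}
\begin{proof}
Let $G_i\subset\operatorname{Aut}(A/\rad^iA)$ be generated by the given torus and by the one-parameter subgroup $\delta$ defining a tight grading. It is a connected algebraic group. Its image in $\operatorname{Aut}(\operatorname{gr}(A/\rad^iA))$ is a torus, and the kernel is unipotent. Choose maximal tori in the groups $G_i$ that contain the image of the given torus and map onto each other. Each of them contains a unique lift of the image of $\delta$. These lifts define the required grading.
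\end{proof}

Let $B$ be a non-negatively graded algebra with $B_0$ semisimple. A graded projective resolution is {\it linear} if its $i$th term is generated in degree $i$. A quasi-hereditary algebra is {\it standard Koszul} if it has such a grading for which all left and right standard modules have linear resolutions. Then it is Koszul, and its Koszul dual is quasi-hereditary, \cite{ADL}. In particular, the grading is tight, and the graded multiplicities in the standard modules are the multiplicities in their radical layers. We use the same term for the category of $B$-modules.

\subsection{Main results}\label{SS_main}
\begin{Thm}\label{Thm:Koszul}
For every Weyl group $W$ and every complex parameter $c$, the category $\OCat_c$ is standard Koszul.
\end{Thm}

By \cite{GGOR}, the Hecke algebra of $W$ with arbitrary nonzero complex parameters is the opposite endomorphism algebra of a projective object in some $\OCat_c$. This object represents the KZ functor. So we get the following.

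\begin{Cor}
Every Iwahori--Hecke algebra of a Weyl group over $\C$ has a non-negative grading with semisimple degree zero part, for which all modules $\operatorname{KZ}(\Delta(\tau))$ are graded.
\end{Cor}

\begin{Thm}\label{Thm:modular}
Suppose that $p$ exceeds a bound depending only on $W$, and that $c$ takes values in $\F_p$. Then $\hat H_c$ is the completion of a Koszul algebra.
\end{Thm}

Let us proceed to the multiplicities. Let $\kappa_\tau\in\Z$ be the scalar by which the sum of all reflections acts on $\tau$. Let $e$ be the least common multiple of the nonzero differences $\kappa_\tau-\kappa_\sigma$. For constant $c$, the category $\OCat_c$ is semisimple unless $c\in\frac1e\Z\setminus\{0\}$. The sign twist identifies $\OCat_c$ with $\OCat_{-c}$, so we may assume that $c>0$. Set
$$D_c(v)_{\tau\sigma}:=\sum_j[\rad^j\Delta(\sigma)/\rad^{j+1}\Delta(\sigma):L(\tau)]\,v^j.$$

Consider matrices $X(z,v)$ over $\Z[v^{\pm1}]((z))$ indexed by $\operatorname{Irr}(W)$. For $t\in\frac1e\Z$, let $X^{[t]}$ be obtained from $X$ by keeping, in the entry $(\tau,\sigma)$, only the term with $z^{t(\kappa_\tau-\kappa_\sigma)}$. If the entries of $X$ are Laurent polynomials, set $X^\dagger(z,v)_{\tau\sigma}:=X(z^{-1},v)_{\sigma\tau}$. Let $G_0$ be the matrix, in the basis of irreducible characters, of multiplication by the class function
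$$w\mapsto\frac{\det_\h(1-zv^{-1}w)}{\det_\h(1-zvw)}.$$
For $t=\frac1e,\frac2e,\ldots$ we define $G_t$ from $G:=G_{t-1/e}$ by
\begin{equation}\label{eq:recursion}
R:=G^{[t]},\qquad G_t:=v^{a}R^\dagger\,G\,R^{-1}v^{-a},
\end{equation}
where $a$ is a diagonal integer matrix chosen so that
\begin{equation}\label{eq:involution}
G_t(z,v)\,G_t(z,v^{-1})=1.
\end{equation}

\begin{Thm}\label{Thm:char}
At each step $R$ is invertible, $a$ exists, and $G_t$ does not depend on the choice of $a$. For positive $c\in\frac1e\Z$, the matrix $D_c(v)$ is the unique matrix over $\Z[v]$ such that $D_c(0)=1$ and
$$D_c(v)=D_c(v^{-1})\,G_c^{[c]}(1,v).$$
\end{Thm}

\subsection{Truncations}\label{SS_trunc}
Take the free $T$-equivariant $H_c$-module with a generator of weight $k\geqslant0$, and let $Q_k$ be its maximal quotient with non-negative weights. Thus $Q_k$ is induced from the $\K[y]\#W$-module $(\K[y]/(y)^{k+1})\#W$. It is projective in the category of equivariant modules with non-negative weights. It is filtered by the modules $\Delta(\tau,j)$ with $0\leqslant j\leqslant k$, where $\Delta(\tau,j)$ denotes $\Delta(\tau)$ with lowest weight $j$. Set
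$$B_{c,d}:=\End_{H_c}^T(Q_0\oplus\ldots\oplus Q_d)^{opp}.$$
This is a quasi-hereditary algebra, compare to \cite[Section 2]{GGOR}. Its standard modules are the parts of weight at most $d$ in $\Delta(\tau,j)$, $0\leqslant j\leqslant d$. By the PBW theorem, the algebra and its standard modules are specializations of free modules of finite rank over $\Z[|W|^{-1}][c]$.

\begin{Lem}\label{Lem:summand}
Let $\K=\C$. For $d\gg0$, the category $\OCat_c$ is a direct summand of $B_{c,d}\operatorname{-mod}$, and its standard objects are standard $B_{c,d}$-modules.
\end{Lem}
\begin{proof}
The difference of $h$ and the weight operator is an endomorphism of every equivariant module. The equivariant objects of $\OCat_c$ on which it has generalized eigenvalue $\mu$ form a direct summand. This summand is equivalent to the sum of the blocks of $\OCat_c$ with $h$-eigenvalues in $\mu+\Z$. In each class modulo $\Z$ that occurs, choose $\mu$ so that all lowest weights of standard objects are non-negative. Take $d$ bigger than all these weights.
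\end{proof}

\section{Modules of quasi-invariants}\label{S_quasi}
\subsection{Definition}\label{SS_E}
Let $Q,Q^\vee$ be the root and coroot lattices. The group $W^a:=W\ltimes Q^\vee$ acts on $\h_\R$ with fundamental alcove $\Alc$. For an affine root $a=\alpha+m$ we write $\bar a:=\alpha$, and $s_a$ for the corresponding reflection. Set
$$S:=\K[\h]\otimes\K[Q^\vee],\qquad Z:=S^W.$$
The basis elements of $\K[Q^\vee]$ are denoted by $u^\lambda$. Extend the $W$-action on $S$ to a $Z$-linear action of $W^a$ by letting the translation by $\lambda$ act as multiplication by $u^\lambda$. The $W$-action on $\Spec S$ is free in codimension $1$, so
\begin{equation}\label{eq:Auslander}
\End_Z(S)=S\#W=\K[\h]\#W^a.
\end{equation}

Fix a prime $p\nmid|W|$ and a $W$-invariant collection $k$ of integers $0\leqslant k_\alpha<p/2$. The {\it slab} of an affine root $a$ is the region $|a|<k_{\bar a}/p$ in $\h_\R$. Distinct parallel slabs have disjoint closures. A {\it small alcove} is a set $\xi=p^{-1}w\Alc$, $w\in W^a$. Let $\Sigma(\xi)$ be the set of affine roots whose slabs contain $\xi$, and put
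$$E_\xi:=\{f\in S\,|\,s_af-f\in\bar aS\text{ for all }a\in\Sigma(\xi)\},\qquad E:=\bigoplus_{\xi\subset\Alc}E_\xi.$$
These are reflexive $Z$-modules stable under $\K[\h]$. They make sense for both $\K=\F$ and $\K=\C$. We note two facts.
\begin{itemize}
\item If $\xi\subset\Alc$, then $\Sigma(\xi)$ consists of roots of the form $\pm\alpha,\pm(1-\alpha)$ with $\alpha>0$. So only finitely many modules $E_\xi$ occur as $p$ and $k$ vary.
\item For $\xi=p^{-1}\Alc$, the module $E_\xi$ is $W$-stable and $E_\xi^W=Z$. So $Z$ is a direct summand of $E$.
\end{itemize}

We write $\bullet^\wedge$ for $\K[[\h]]^W\otimes_{\K[\h]^W}\bullet$, and $\hat Z,\hat E$ for the completions at the point $(0,1)\in\Spec Z$. By averaging, we fix a $W$-equivariant isomorphism $\hat S\cong\K[[V]]$ defined over $\Z[|W|^{-1}]$. So $\hat Z=\K[[V]]^W$.

\subsection{Double affine Hecke algebras}\label{SS_Hecke}
We treat two cases at once. In each of them $W^a$ acts on a variety $\Ss$ with a base point $o$, and each affine root $a$ gives two functions $f_a,f'_a$ on $\Ss$.
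\begin{itemize}
\item[(t)] $\K=\F$, $\Ss=\h$, $o=0$, $f_a=a$, and $f'_a=a-k_{\bar a}$.
\item[(q)] $\K=\C$, $\Ss=\Spec\C[Q]$, and $o=1$. We fix a primitive $p$th root of unity $\zeta$, write $X^\mu$ for the characters of $\Ss$, and put $X^{\alpha+m}:=\zeta^mX^\alpha$. Then $f_a=X^a-1$ and $f'_a=X^a-\zeta^{k_{\bar a}}$.
\end{itemize}
The action satisfies $wf_a=f_{wa}$. The stabilizer of $o$ is $W\ltimes pQ^\vee$. We identify it with $W^a$ by rescaling.

Let $\Hk\subset\K(\Ss)\#W^a$ be generated by $\K[\Ss]$ and the elements
$$\Ts_a:=\vartheta_a\Big(1+\frac{f'_a}{f_a}(s_a-1)\Big),$$
where $a$ runs over the simple affine roots. Here $\vartheta_a=1$ in case (t). In case (q), $\vartheta_a$ is the $p$th root of unity with $\vartheta_a^{-2}=\zeta^{k_{\bar a}}$. So $\Hk$ is the trigonometric Cherednik algebra in case (t), and the double affine Hecke algebra at $q=\zeta$ in case (q).

We use the following standard facts, see \cite{Ch,VV}. The $\Ts_a$ satisfy the braid relations and $(\Ts_a-\vartheta_a)(\Ts_a+\vartheta_a^{-1})=0$. Their products $\Ts_w$, $w\in W^a$, form a basis of the left $\K[\Ss]$-module $\Hk$. Let $Y^\lambda$, $\lambda\in Q^\vee$, be the Bernstein elements. Then $\Hk=\bigoplus_{w\in W}\K[\Ss]\Ts_w\K[Y]$, and the subalgebra
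$$P:=\K[\Ss]^{W^a}\otimes\K[Y^p]^W$$
is central. In particular, $\Hk$ is a maximal Cohen--Macaulay $P$-module.

The completed local ring of $\Ss$ at $o$ is $O:=\K[[\h]]$; in case (q) we use the exponential map. Set $\Hk^\wedge:=O^W\otimes_{\K[\Ss]^{W^a}}\Hk$.

\begin{Prop}\label{Prop:End}
In both cases, $\Hk^\wedge\cong\End_{Z^\wedge}(E^\wedge)$.
\end{Prop}
\begin{proof}
{\it Step 1}. The small alcoves $\xi=p^{-1}w\Alc$ lying in $\Alc$ are in bijection with the points $w^{-1}o$ of the orbit of $o$. Let $1_\xi\in\Hk^\wedge$ be the corresponding idempotents. For $\eta=p^{-1}w'\Alc\subset\Alc$, the map $b\mapsto w'bw^{-1}$ embeds $1_\eta\Hk^\wedge1_\xi$ into $\Frac(O)\#W^a$, where $W^a$ now stands for the rescaled stabilizer. Denote the image by $\Hk(\xi,\eta)$. It is a projective left $O$-module. Extend the definition to all small alcoves by $\Hk(g\xi,g'\eta):=g'\Hk(\xi,\eta)g^{-1}$. We get a category whose objects are the small alcoves.

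Let us see what the generator $\Ts_a1_\xi$ contributes. Write $wa=\beta+m$, and let $\eta=p^{-1}ws_a\Alc$. The wall between $\xi$ and $\eta$ is $\beta=-m/p$, and $\beta>-m/p$ on $\xi$.

Suppose that $p\nmid m$. Then $f_a$ is invertible at $w^{-1}o$, and we can replace $\Ts_a1_\xi$ with $(f'_a/f_a)s_a1_\xi$. This gives the function $f'_{-wa}/f_{-wa}\in\Hk(\xi,\eta)$. It is a unit of $O$ unless $-m\equiv k_\beta \bmod p$, in which case it is $\beta$ times a unit. The latter happens exactly when the step from $\xi$ to $\eta$ enters a slab.

Suppose that $p\mid m$. The wall is then the zero set of the affine root $b=\beta+m/p$. Modulo $O$ and up to a unit, we get $\partial_b:=\beta^{-1}(s_b-1)$ if $k_\beta\neq0$, and $s_b$ if $k_\beta=0$. In both cases $s_b\in\Hk(\xi,\xi)$, and hence $1\in\Hk(\xi,s_b\xi)$.

Therefore our category is generated by $O$ and the following morphisms:
\begin{itemize}
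\item[(i)] $g:\xi\to g\xi$ for $g\in W^a$;
\item[(ii)] for adjacent $\xi,\eta$, the element $\beta:\xi\to\eta$ if the step enters a slab in the direction $\beta$, and $1:\xi\to\eta$ otherwise;
\item[(iii)] $\partial_b:\xi\to\xi$, if $b=0$ is a wall of $\xi$ and $k_{\bar b}\neq0$.
\end{itemize}

{\it Step 2}. The algebra $\Frac(O)\#W^a$ acts faithfully on $\Frac(O)[Q^\vee]$. We claim that $\Hk(\xi,\eta)$ maps $E_\xi^\wedge$ to $E_\eta^\wedge$. This is clear for (i) and (ii).

In (iii) we have $b\in\Sigma(\xi)=\Sigma(s_b\xi)$. So, for $f\in E^\wedge_\xi$, the element $f':=\partial_bf$ lies in $S^\wedge$, is $s_b$-invariant, and satisfies $\bar bf'\in E_\xi^\wedge$. For $a\in\Sigma(\xi)$, $a\ne\pm b$, we have $\bar b(s_af'-f')\equiv s_a(\bar bf')-\bar bf'\equiv0$ modulo $\bar a$. The linear forms $\bar a,\bar b$ are not proportional. Hence $f'\in E_\xi^\wedge$.

We conclude that
\begin{equation}\label{eq:inclusion}
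\Hk(\xi,\eta)\subset\Hom_{Z^\wedge}(E_\xi^\wedge,E^\wedge_\eta)\subset\Frac(O)\#W^a,
\end{equation}
where the second inclusion follows from (\ref{eq:Auslander}).

{\it Step 3}. A projective $O$-module is the intersection of its localizations in codimension $1$. So it suffices to show that the first inclusion in (\ref{eq:inclusion}) becomes an equality after completing at each height one prime of $O^W$. If all roots are invertible there, this follows from (i), (ii) and (\ref{eq:Auslander}).

Otherwise the completion of $O$ is a product of discrete valuation rings indexed by an orbit of root hyperplanes. Thanks to (i), it is enough to consider the morphisms cut out on both sides by the idempotent of one factor, $O_\beta$. The roots other than $\pm\beta$ are units in $O_\beta$. So $1:\xi\to\eta$ is an isomorphism whenever $\xi,\eta$ are not separated by the boundary of a slab in the direction $\beta$.

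Suppose that $\xi$ lies outside of these slabs, and let $b=\beta+m$ define one of the two nearest root hyperplanes in this direction. Then $s_b$ is an endomorphism of $\xi$. This is clear if $k_\beta=0$. Otherwise we enter the slab, apply $\partial_b$ and come back, which gives $\partial_b\circ\beta=-(s_b+1)$. It follows that $1:\xi\to s_b\xi$ is a morphism, and so $1$ identifies all objects outside of the slabs. By (i), the endomorphism algebra of such an object contains all $g\in W^a$ whose linear parts preserve $\pm\beta$. By (\ref{eq:Auslander}), these elements and $O_\beta$ generate the full endomorphism algebra of the corresponding module $O_\beta[Q^\vee]$.

Finally, suppose that $\xi$ lies in the slab of $b$. The identity $\partial_b\circ\beta+\beta\circ\partial_b=-2$ exhibits $\xi$ as a direct summand of two copies of an object outside of the slabs. So the equality holds for all objects.
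\end{proof}

In particular, the center of $\Hk^\wedge$ is $Z^\wedge$. The point $(0,1)$ gives a maximal ideal $\mathfrak m$ in the center of $\Hk$. The completion of $\Hk$ at $\mathfrak m$ is $\hat\Hk=\End_{\hat Z}(\hat E)$.

\subsection{From trigonometric to rational algebras}
\begin{Prop}\label{Prop:rational}
Let $\K=\F$, let $c$ take values in $\F_p$, and choose $k_\alpha\equiv\pm c_\alpha$. Then $\hat H_c\cong\End_{\hat Z}(\hat E)$.
\end{Prop}
\begin{proof}
A twist by a linear character of $W$ changes the sign of $c$ on any given class of roots. So we can ignore the signs. Let $\Hk$ be the algebra of case (t).

{\it Step 1}. We claim that $\mathfrak m$ is the only maximal ideal of the center of $\Hk$ over the point $(0,1)\in\Spec P$. The element $\sum_{\mu\in W\lambda}Y^{p\mu}$ is central. So it equals $\sum_\mu g_\mu u^\mu$, where $u^\mu$ is the translation by $p\mu$, and $g_\mu\in\F(\h)$ is invariant under the translations by $\h(\F_p)$. The poles of $g_\mu$ lie on translates of root hyperplanes by $\h(\F_p)$. By Proposition \ref{Prop:End}, $g_\mu$ is regular at $0$, and so it is a polynomial. At infinity $\Ts_a$ tends to $s_a$. Hence the $g_\mu$ are constant, and $\sum_{\mu\in W\lambda}Y^{p\mu}=\sum_{\mu\in W\lambda}u^\mu$. The claim follows.

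{\it Step 2}. Cherednik's differential representation realizes $\Hk$ as the algebra generated by $\F[Y]$, $W$ and the trigonometric Dunkl operators on the torus $\Spec\F[Y]$. We use crystalline differential operators, so the realization is faithful by a comparison of symbols. Choose a $W$-equivariant identification of the completion of $\F[Y]$ at $1$ with $\F[[x]]$. Then $1-Y^{-\alpha^\vee}$ is a unit times a linear equation of the mirror of $s_\alpha$. So the trigonometric and the rational Dunkl operators generate the same algebra over $\F[[x]]\#W$. In other words, the completion of $\Hk$ along $Y^p=1$ is isomorphic to the completion of $H_c$ along $x^p=0$.

{\it Step 3}. Let $F$ be the fiber over $x^p=0$ of the spectrum of the center of $H_c$. It is cut out by $n$ equations in a variety of dimension $2n$. By Step 2, it is finite over $\h/W^a$. So each irreducible component of $F$ surjects onto $\h/W^a$ and, by Step 1, contains $\mathfrak m$. Thus $F$ is connected.

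The variety $F$ is also finite and $T$-equivariant over the cone $\Spec\F[y^p]^W$. Being connected, it has exactly one point over the vertex. This point is $\mathfrak m$. Indeed, it supports the quotient of the polynomial representation by $(x^p)^W_+$. That module is generated by $1$, which is an eigenvector of the trigonometric Dunkl operators with eigenvalue in $\h(\F_p)$. We conclude that $\hat H_c\cong\hat\Hk$.
\end{proof}

\section{Weights}\label{S_weights}
\subsection{Main result}
A grading on $\K[V]$ will be called {\it admissible} if it comes from a $W$-stable grading of $V^*$ by positive rational numbers whose sum, with multiplicities, is $2n$.

\begin{Prop}\label{Prop:grading}
Let $\K=\F$, with $p$ exceeding a bound that depends only on $W$. For every $k$, the algebra $\End_{\hat Z}(\hat E)$ has a tight grading whose restriction to $\hat Z=\F[[V]]^W$ comes from an admissible grading.
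\end{Prop}

We first construct such a grading over $\C$. In Sections \ref{SS_braid} and \ref{SS_Frob}, $\Hk$ is the algebra of case (q).

\subsection{The double affine braid group}\label{SS_braid}
Let $Q^a$ be the lattice spanned by the affine roots. The group $\Br$ is generated by elements $\Ts_a$ subject to the braid relations and by a copy $\{X^\mu\}$ of $Q^a$. The remaining relations are $\Ts_aX^\mu=X^\mu\Ts_a$ if $\langle\mu,a^\vee\rangle=0$, and $\Ts_aX^\mu\Ts_a=X^{s_a\mu}$ if $\langle\mu,a^\vee\rangle=1$. Let $q$ be the central element corresponding to the constant function $1\in Q^a$. Set $\Ts'_a:=\Ts_a^{-1}X^{-a}$.

We need a theorem of van der Lek, \cite{vdL}, in the case of an untwisted affine Cartan matrix. Fix $\iota$ in the upper half-plane and identify $\h$ with $\h^*$ by the normalized invariant form. The abelian variety $\mathsf A=\h/(Q+\iota Q^\vee)$ carries a $W$-equivariant principal $\C^\times$-bundle $\mathsf L$, the theta bundle. Let $U$ be the complement of the branch divisor in $\mathsf L/W$. Then $\pi_1(U)=\Br$, and $q$ is the class of a fiber. The elements $\Ts_a,\Ts'_a$ are small loops around components of the branch divisor, and all components occur.

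Consider the quotient of $\C\Br$ by the relations
\begin{equation}\label{eq:quadratic}
(\Ts-\vartheta_a)(\Ts+\vartheta_a^{-1})=0,\qquad \Ts=\Ts_a,\Ts'_a.
\end{equation}
It is spanned by the elements $X^\mu\Ts_w$. Indeed, the relations allow us to move $X^{\pm a}$, and every $X^{\pm\mu}$ with $\langle\mu,a^\vee\rangle\in\{0,1\}$, to the left of $\Ts_a$, and these elements generate $Q^a$. The operators of Section \ref{SS_Hecke}, with $\zeta$ replaced by $q$ in the definition of $X^{\alpha+m}$, satisfy all the relations. So the $X^\mu\Ts_w$ form a basis. Imposing $q=\zeta$ we get $\Hk$. Imposing $q=\zeta(1+\epsilon)$ with $\epsilon^2=0$ we get a flat deformation $\Hk_\epsilon$ of $\Hk$.

This deformation induces a Poisson bracket on the center of $\Hk$. It can be computed in the crossed product, where it is given by a nonzero multiple of $\{X^{p\mu},u^\lambda\}=\langle\mu,\lambda\rangle X^{p\mu}u^\lambda$. So the bracket on $\hat Z$ comes from a symplectic structure on $\hat S$. The kernel of $\Hk_\epsilon\to\Hk/\mathfrak m\Hk$ is polycentral and hence has the Artin--Rees property. Therefore the corresponding completion $\hat\Hk_\epsilon$ is a flat deformation of $\hat\Hk$ inducing the same bracket.

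\subsection{Frobenius grading}\label{SS_Frob}
\begin{Prop}\label{Prop:Frob}
The algebra $\hat\Hk$ has a tight grading for which the bracket on $\hat Z$ has degree $-2$.
\end{Prop}
\begin{proof}
{\it Step 1}. Let $N_1,\ldots,N_r$ be the simple $\hat\Hk$-modules. Choose a prime $\ell$ and an isomorphism $\C\cong\overline\Q_\ell$ such that $\Br$ preserves a lattice in each $N_i$. Call a finite dimensional module {\it bounded} if it has this property. Bounded modules are the continuous representations of the profinite completion $\widehat\Br$, and they are closed under extensions.

The $\overline\Z_\ell$-form of $\Hk$ is finite over that of $P$. So a simple module is bounded if and only if its $P$-character is integral. The blocks of finite dimensional $\Hk$-modules correspond to the maximal ideals of the center. It follows that, in each block, either all simples are bounded or none is.

Choose a finitely generated field containing the $2p$th roots of unity over which $U$, a base point, the components of the branch divisor, and the curve of Step 3 are defined. Its absolute Galois group acts on $\widehat\Br$. Let $\chi$ be the cyclotomic character. An element $\sigma$ sends $q$ to $q^{\chi(\sigma)}$, and it sends each of $\Ts_a,\Ts'_a$ to a conjugate of its $\chi(\sigma)$th power. We have $\chi(\sigma)\equiv1\bmod 2p$, and the two roots in (\ref{eq:quadratic}) are distinct $2p$th roots of unity. So twisting by $\sigma$ is an autoequivalence of the categories of bounded $\Hk$- and $\Hk_\epsilon$-modules.

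{\it Step 2}. Let us show that the Galois orbit of each $N_i$ is finite. A twist sends the block of $\mathfrak m$ to the block of some $\mathfrak m'$. The completions of the center at $\mathfrak m$ and $\mathfrak m'$ are the centers of these blocks, so they are isomorphic.

Let $I$ be the ideal of the center generated by the images of all its derivations. Its formation commutes with completion. The derivations of $\C[[V]]^W$ are the $W$-invariant vector fields. They vanish at $0$, and the Euler field is one of them. So the completion of $I$ at $\mathfrak m'$ is the maximal ideal. Hence $\mathfrak m'$ is an isolated point of the zero locus of $I$, and there are finitely many such points.

{\it Step 3}. Over a dense smooth open subset of $\mathsf A/W$, the variety $U$ is a principal $\C^\times$-bundle. Let $C\subset\mathsf A/W$ be a general complete intersection curve. Let $C^\circ\subset C$ be an open subset over which $U$ is a trivial bundle, and take the base point on a section over $C^\circ$. By the Lefschetz theorem, $\pi_1(C^\circ)$ and $q$ generate $\Br$. So the $N_i$ are irreducible local systems on $C^\circ$, and $\Ext^1_\Hk(N_i,N_j)$ embeds into $H^1(C^\circ,N_i^*\otimes N_j)$.

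Some power of the loop around a puncture is a product of a power of $q$ and a power of a small loop around the branch divisor. So it has finite order in $\Hk$. Hence every extension of $\Hk$-modules splits near the punctures. Writing $\jmath:C^\circ\hookrightarrow C$, we get
\begin{equation}\label{eq:parabolic}
\Ext^1_\Hk(N_i,N_j)\subset H^1(C,\jmath_*(N_i^*\otimes N_j)).
\end{equation}

Choose a closed point of good reduction in a model of our field, with residue characteristic $p'$ prime to $2p\ell$ and to the pro-orders of the monodromy groups of the $N_i$. This is possible because these groups are virtually pro-$\ell$. The $N_i$ and their extensions factor through the prime-to-$p'$ fundamental group, so they specialize to the reduction of $C^\circ$. By Step 2, some power $\sigma$ of a Frobenius element fixes all $N_i$. Let $\mathsf q$ be the cardinality of the corresponding finite field.

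Each $N_i$ is now a geometrically irreducible Weil sheaf on a curve. After a twist its determinant has finite order, \cite[1.3.4]{D}, and then it is pure of weight $0$ by \cite[Th\'eor\`eme VII.6]{La}. By \cite[Th\'eor\`eme 3.2.3]{D}, the right hand side of (\ref{eq:parabolic}) is pure of weight $1$.

{\it Step 4}. The algebras $\hat\Hk,\hat\Hk_\epsilon$ are the endomorphism algebras of the forgetful functors on the categories of finite dimensional modules with composition factors $N_i$. So $\sigma$ acts on them, and $\sigma(\epsilon)=\mathsf q\epsilon$. We have
\begin{align*}
\hat\Hk/\rad\hat\Hk&=\bigoplus_i\End(N_i),\\
\rad\hat\Hk/\rad^2\hat\Hk&=\bigoplus_{i,j}\Ext^1_\Hk(N_i,N_j)^*\otimes\Hom(N_i,N_j).
\end{align*}
By Step 3, the eigenvalues of $\sigma$ on these spaces have absolute values $1$ and $\mathsf q^{1/2}$, respectively. So on the $j$th radical layer they have absolute value $\mathsf q^{j/2}$. Let $\hat\Hk_j$ be the sum of the generalized eigenspaces with this absolute value. This is a tight grading. Finally, $\{\sigma f,\sigma g\}=\mathsf q\,\sigma\{f,g\}$ for $f,g\in\hat Z$, so the bracket has degree $-2$.
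\end{proof}

\subsection{Reduction modulo $p$}
The grading of Proposition \ref{Prop:Frob} need not be linear in our integral coordinates on $V$. The next lemma lets us correct this.

\begin{Lem}\label{Lem:lift}
Let $M$ be a reflexive module over $\hat Z=\C[[V]]^W$ such that $\End(M)$ is Cohen--Macaulay. Then every derivation of $\hat Z$ lifts to a derivation of $M$.
\end{Lem}
\begin{proof}
Let $\mathcal D$ be the module of pairs consisting of a derivation and its lift. It is reflexive. Let $\mathcal I\cong\mathcal D/\End(M)$ be its image in $\Der(\hat Z)$.

We have $M=((\C[[V]]\otimes_{\hat Z}M)^{**})^W$. At a prime of height at most $2$ the double dual is projective over $\C[[V]]$. So there $M$ is a summand of a sum of copies of $\C[[V]]$, and all derivations lift. At a prime of height at least $3$, the depth lemma shows that $\mathcal I$ has depth at least $2$. Hence $\mathcal I$ is reflexive and equals $\Der(\hat Z)$.
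\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:grading}]
{\it Step 1}. Take the grading on $\hat\Hk=\End(\hat E_\C)$ from Proposition \ref{Prop:Frob}. Its Euler derivation on $\hat Z$ lifts to a $W$-invariant vector field on the formal neighborhood of $0$ in $V$. This field is semisimple, since its nilpotent part kills the invariants. So it is made linear by a $W$-equivariant automorphism $\psi$ tangent to the identity.

Its eigenvalues on $V^*$ are positive rational numbers, because each eigenspace has an invariant in some positive symmetric power. The bracket is nondegenerate at $0$ and has degree $-2$, so the eigenvalues add up to $2n$. The automorphism $\psi$ is the exponential of a derivation. By Lemma \ref{Lem:lift}, it lifts to $\hat E_\C$. After conjugating by this lift, the grading on $\hat Z$ is admissible.

Every idempotent of $\hat\Hk$ is conjugate to one of degree $0$. As $\hat Z$ is a summand of $\hat E_\C$, we have $\hat E_\C\cong\hat\Hk e_0$ for an idempotent $e_0$ of degree $0$. So each $\hat E_{\xi,\C}$ is the completion of a finitely generated graded $\C[V]^W$-module $M_\xi$, and the induced grading on the endomorphism algebra of their sum is tight. Tightness is not affected by changing the positive multiplicities of the summands.

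{\it Step 2}. Choose a finitely generated ring $\mathsf R\subset\C$ containing $|W|^{-1}$ over which the admissible grading and the $M_\xi$ are defined. The ring $\C[[V]]^W$ is flat over $\mathsf R[[V]]^W$. So the isomorphism $\hat M_\xi\to\hat E_{\xi,\C}$ is a $\C[[V]]^W$-linear combination of homomorphisms defined over $\mathsf R[[V]]^W$. Replace the coefficients by their constant terms. The resulting map is still surjective. After enlarging $\mathsf R$, it is defined and surjective over $\mathsf R[[V]]^W$.

By generic flatness we may further assume that the formation of $E_\xi$ and of $\Hom(M_\xi,M_\eta)$ commutes with all base changes $\mathsf R\to\F$, and that $M_{\xi,\F}$ is torsion-free of the same rank as $M_\xi$. Then $\hat M_{\xi,\F}\cong\hat E_{\xi,\F}$. We may also assume that the degree zero part of the endomorphism algebra remains semisimple, and that this algebra remains generated in degrees $0$ and $1$. There are homomorphisms $\mathsf R\to\F$ in all sufficiently large characteristics.

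{\it Step 3}. By Section \ref{SS_E}, only finitely many sets $\{\Sigma(\xi)\,|\,\xi\subset\Alc\}$ occur. For each of them choose one pair $(p,k)$ that realizes it, and apply Steps 1 and 2. This proves the proposition with a uniform bound on the characteristic.
\end{proof}

\section{Koszulity}\label{S_Koszul}
\subsection{Serre duality}
Let $p\gg0$ and let $c$ take values in $\F_p$. By Propositions \ref{Prop:rational}, \ref{Prop:grading} and Lemma \ref{Lem:commute}, the algebra $\hat H_c$ has a $T$-stable tight grading. Let $A$ be the direct sum of the graded components. It is the endomorphism algebra of a graded reflexive module over its center $\mathsf Z\cong\F[V]^W$. It is Cohen--Macaulay and has finite global dimension. By admissibility, $\mathsf Z$ is Gorenstein with canonical module generated in degree $2n$.

\begin{Lem}\label{Lem:Serre}
Let $M,N$ be finitely generated graded $A$-modules such that $\Ext^*(M,N)$ is finite dimensional. Then the component of degree $j$ in $\Ext^i(M,N)$ is dual to the component of degree $-2n-j$ in $\Ext^{2n-i}(N,M)$.
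\end{Lem}
\begin{proof}
The trace form gives a graded bimodule map $A\to\Hom_{\mathsf Z}(A,\mathsf Z)$. It is an isomorphism, as both sides are reflexive and $A$ is Azumaya in codimension $1$. Since $A$ is Cohen--Macaulay and $M,N$ are perfect, we get
$$R\Hom_A(N,M)\cong R\Hom_{\mathsf Z}(R\Hom_A(M,N),\mathsf Z).$$
It remains to apply local duality over $\mathsf Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:modular}]
Since $A_0$ is semisimple, $\Ext^i(A_0,A_0)$ lies in degrees $\leqslant-i$. By Lemma \ref{Lem:Serre}, it also lies in degrees $\geqslant-i$. So $A$ is Koszul.
\end{proof}

\subsection{Resolutions of Verma modules}
\begin{Prop}\label{Prop:linear}
The completion of $\Delta(\tau)$ has a $T$-stable grading for which its minimal projective resolution over $\hat H_c$ is linear.
\end{Prop}
\begin{proof}
We omit the completions of Verma modules from the notation.

{\it Step 1}. The module $\Delta(\tau,0)$ is projective in the category of equivariant modules with non-negative weights, and it has a simple head. So it is the quotient of the equivariant projective cover of its head by the submodule generated by the vectors of negative weight. That cover is, up to a shift of weights, $\hat H_ce'$ for a $T$-invariant idempotent $e'\in A_0$. Hence $\Delta:=\Delta(\tau)$ is graded and generated in degree $0$. The same applies to the modules $\Delta^-(\sigma)$.

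{\it Step 2}. By the Koszul complex, $R\Hom(\Delta,\hat H_c)=\Delta^r[-n]$. Here $\Delta^r$ is the right module induced from an irreducible representation $\tau'$ of $W$ on which the $y$'s act by zero. It has a simple head, and so is generated in a single degree, say $-m$.

Let $P_\bullet$ be the minimal graded resolution of $\Delta$. Its dual is the minimal resolution of $\Delta^r$. So the generators of $P_i$ have degrees at least $i$ and at most $i+m-n$. In particular, $m\geqslant n$, and it remains to prove that $m=n$.

{\it Step 3}. By the PBW theorem, $\Delta^r\otimes^L\Delta^-(\sigma)=\tau'\otimes_W\sigma$. Choose $\sigma$ so that this space is nonzero, and put $\Delta^-:=\Delta^-(\sigma)$. We get a nonzero map from $\Delta^-$ to the restricted dual of $\Delta^r$. Its image is generated by the top weight space, so it is the simple socle. Hence the one-dimensional space $\Delta^r\otimes\Delta^-$ is the tensor product of the two heads. We conclude that $\Ext^*(\Delta,\Delta^-)$ is one-dimensional, of cohomological degree $n$ and degree $-m$.

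Exchange the roles of $x$ and $y$. We see that $\Ext^n(\Delta^-,\Delta)$, which is nonzero by Lemma \ref{Lem:Serre}, lies in some degree $-m'$ with $m'\geqslant n$. The same lemma gives $m+m'=2n$. So $m=n$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:Koszul}}\label{SS_proof}
Let us first show that, for $p,c$ as above and all $d$, the $\F$-algebra $B_{c,d}$ is standard Koszul.

For an equivariant module $M$, let $\operatorname{tr}M$ be its quotient by the (closed) submodule generated by the vectors of negative weight. The completion of $Q_k$ is obtained by applying $\operatorname{tr}$ to a free $\hat H_c$-module. So $B_{c,d}$ inherits a non-negative grading. Its degree zero part is obtained from $A_0$ by the same construction, and so is semisimple.

Let $0\leqslant j\leqslant d$. Applying $\operatorname{tr}$ to the Koszul resolution of $\Delta(\tau,j)$, we get the complex induced from the part of the Koszul complex of $\F[y]$ with non-negative weights. So it is still a resolution, and its terms are summands of sums of the modules $Q_k$, $k\leqslant j$. The minimal resolution $P_\bullet$ is a direct summand of the completed Koszul resolution with contractible complement. Hence $\operatorname{tr}P_\bullet$ has the same properties. Its part of weight at most $d$ is a projective resolution of the standard $B_{c,d}$-module, and it is linear by Proposition \ref{Prop:linear}.

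The right standard modules are handled by the anti-involution of $H_c$ that exchanges $x$ and $y$ and inverts the elements of $W$. Note that Proposition \ref{Prop:linear} holds for every $T$-stable tight grading.

Now fix $d$. The algebra $B_{c,d}$ is standard Koszul if and only if it has a tight grading for which the standard modules have linear resolutions of length at most $n$. All dimensions and degrees involved are bounded. By Chevalley's theorem, this condition defines a constructible subset of $\Spec\Z[|W|^{-1}][c]$. Suppose that the complement has a point of characteristic $0$. Then it has a point over a number field, and it contains the reductions of that point at almost all primes. At a large prime that splits completely the reduction is $\F_p$-valued. This contradicts what we have just proved.

So $B_{c,d}$ is standard Koszul for all complex $c$. The theorem now follows from Lemma \ref{Lem:summand}.\qed

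\section{Wall-crossing and characters}\label{S_char}
In this section the parameter is constant, and we prove Theorem \ref{Thm:char}.

\subsection{Shift and wall-crossing bimodules}\label{SS_bimod}
We need the following results over $\C$, see \cite[Sections 3, 8]{BEG} and \cite[Sections 3, 4]{L3}. There is an integer $N>0$ with the properties listed below. It is chosen to kill the permutation of $\operatorname{Irr}(W)$ induced by the shift of the parameter.
\begin{itemize}
\item[(a)] For $\gamma$ outside of a finite subset $\Gamma\subset\frac1e\Z\setminus\Z$, the product of $N$ shift bimodules is a Morita equivalence from $H_\gamma$ to $H_{\gamma+N}$ that sends $\Delta(\tau)$ to $\Delta(\tau)$.
\item[(b)] For rational $\gamma>0$, there is a label preserving highest weight equivalence $\OCat_\gamma\cong\OCat_{\gamma+N}$.
\item[(c)] Let $\gamma>0>\gamma'$ be rational with $\gamma-\gamma'\in N\Z$. There is a Harish-Chandra $H_{\gamma'}$-$H_\gamma$-bimodule $\B$ such that $\B\otimes^L_{H_\gamma}\bullet$ is an equivalence $D^b(\OCat_\gamma)\xrightarrow{\sim}D^b(\OCat_{\gamma'})$ sending $\Delta(\tau)$ to $\nabla(\tau)$.
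\end{itemize}
In (c) we also get an equivalence of the derived categories of all finitely generated modules. Indeed, the cones of the unit and the counit have Harish-Chandra cohomology and annihilate the category $\OCat$. So they vanish, because a nonzero Harish-Chandra bimodule has a nonzero tensor product with some object of $\OCat$, \cite[Section 3]{L3}.

All these bimodules are $T$-equivariant via the adjoint action of $h$. Those in (a) are defined over a finite localization of $\Z$ with $\gamma$ adjoined. By generic flatness, for $p\gg0$, (a) holds for all $\gamma\in\F_p$ outside of the reduction of $\Gamma$. Similarly, any given bimodule from (c) remains a derived equivalence modulo $p\gg0$. These equivalences identify the centers $T$-equivariantly. The spectrum of the center has a unique $T$-fixed point by the proof of Proposition \ref{Prop:rational}, so they pass to the algebras $\hat H_\gamma$.

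\subsection{Graded lifts}
\begin{Lem}\label{Lem:graded_equiv}
Let $\B$ be a $T$-equivariant $\hat H_{c'}$-$\hat H_c$-bimodule that gives a derived equivalence, where $c,c'\in\F_p$. Then, for suitable $T$-stable tight gradings, it gives an equivalence of the derived categories of graded $T$-equivariant modules.
\end{Lem}
\begin{proof}
{\it Step 1}. We claim that in Proposition \ref{Prop:grading} all of $V^*$ has degree $1$. The group $\operatorname{SL}_2(\F)$ acts on $H_c$ via $V=\h\otimes\F^2$. It preserves the radical filtration of $\hat H_c$ and so the induced filtration of $\hat Z$. The automorphisms of $\hat Z$ lift to automorphisms of $\F[[V]]$ normalizing $W$. Suppose that the two copies of $\h$ in $V^*$ have different degrees. Then the filtration defines a flag in the three-dimensional space of quadratic invariants, and so its stabilizer is virtually pro-solvable. Hence $\operatorname{SL}_2(\F)$ acts trivially on $\hat Z$, which is false.

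{\it Step 2}. Fix the grading on $\hat H_{c'}$. The left module $\B$ has no self-extensions, so it has a $T$-stable grading, compare to Vologodsky's appendix to \cite{BF}. Let us recall the argument. The twists of $\B$ by $s\in\F^\times$ form a flat family. As $\Ext^1(\B,\B)=0$, the identity at $s=1$ extends to an isomorphism with the constant family for $s$ in an open set. So the pro-algebraic group of automorphisms of $\B$ covering elements of $T\times\F^\times$ surjects onto $T\times\F^\times$. A maximal torus containing $T$ gives a grading by rational numbers. We make it integral by shifting the indecomposable summands.

{\it Step 3}. This grading induces a $T$-stable grading $\delta'$ on $\hat H_c=\End(\B)^{opp}$. By Lemma \ref{Lem:commute}, there is a tight grading $\delta$ commuting with $T$ and $\delta'$. On $\hat Z$ the two gradings can be linearized simultaneously, so they coincide there by Step 1. Thus $\delta-\delta'$ is a $\hat Z$-linear grading of $\End_{\hat Z}(\hat E)$. It is inner, because it is induced from a $\hat Z$-linear grading of $\hat E\cong\hat H_ce_0$, where $e_0$ is an invariant idempotent. So $\delta$ and $\delta'$ have the same categories of graded modules.
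\end{proof}

\subsection{Gram matrices}
Let $c$ be an integer, and view it as a parameter in $\F_p$. Give $\Delta(\tau)$ the lowest weight $-c\kappa_\tau$, and grade it so that it is generated in degree $0$. The difference of $h$ and the weight operator acts on all these modules by the same scalar. So the weights of the $\Ext$'s between them are divisible by $p$. Set
$$G(c)_{\tau\sigma}:=\sum_{i,m,j}(-1)^iz^mv^j\dim\Ext^i(\Delta(\tau),\Delta(\sigma))_{pm,j},$$
where the subscript indicates the weight and the degree. Each coefficient can be computed in $B_{c,d}$ for $d\gg0$.

Let $D(z,v)$ be the matrix of graded multiplicities of simples in standards, with the same convention for $z$. The anti-involution from Section \ref{SS_proof} fixes the simples and preserves the radical filtration. So the multiplicities in the costandard modules are given by $D(z,v^{-1})$. Since standard and costandard modules are dual for the Euler form,
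\begin{equation}\label{eq:Gram}
G(c)=D(z,v^{-1})^{-1}D(z,v).
\end{equation}
In particular, $G(c)$ satisfies (\ref{eq:involution}). The same formula, with $z=1$, holds in the graded category $\OCat_\gamma$ over $\C$.

\begin{Lem}\label{Lem:initial}
We have $G(0)=G_0$.
\end{Lem}
\begin{proof}
The completed Weyl algebra is $T\times W$-equivariantly Morita equivalent to $\F[[x^p,y^p]]$, and the polynomial representation corresponds to $\F[[x^p]]$. So $\hat H_0$ is Morita equivalent to $\F[[x^p,y^p]]\#W$ with its usual grading, and $\Delta(\tau)$ corresponds to $\F[[x^p]]\otimes\tau$. Now use the Koszul resolution.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:char}}
Fix an upper bound for $t\in\frac1e\Z_{>0}$. Let $N'$ be a multiple of $N$ that is large compared with this bound and with the elements of $\Gamma$. Take $p\gg N'$ with $p\equiv-1\bmod eN$. Set $c_t:=(p+1)t$. This is a multiple of $N$ congruent to $t$ modulo $p$. We follow $G(c)$ as $c$ runs over the non-negative multiples of $N$.

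{\it Step 1}. An integer in our range that is congruent to $\gamma\in\Gamma$ has the form $(p+1)\gamma+jp=c_{\gamma+j}-j$. So it lies at a distance less than $N'$ from some $c_t$ with $t>0$. Apply (a) and Lemma \ref{Lem:graded_equiv}. We see that, between $0$ and $c_{1/e}-N'$, and between $c_t+N'$ and $c_{t+1/e}-N'$, the matrix $G(c)$ can only change by conjugation with a diagonal matrix $v^a$.

Suppose that both $G$ and $v^aGv^{-a}$ satisfy (\ref{eq:involution}). Then $G$ commutes with $v^{2a}$, hence with $v^a$, and the two matrices coincide. So $G(c)$ is constant on each of the intervals above. This also shows that $G_t$ in (\ref{eq:recursion}) is independent of $a$.

{\it Step 2}. Let $c=c_t\pm N'$. It is the reduction of $\gamma=t\pm N'$. Consider a term $z^m$ in $G(c)_{\tau\sigma}$ with $m=t(\kappa_\tau-\kappa_\sigma)$. It corresponds to placing the lowest weight of $\Delta(\tau)$ at height
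$$pm-c(\kappa_\tau-\kappa_\sigma)=-\gamma(\kappa_\tau-\kappa_\sigma)$$
above that of $\Delta(\sigma)$. This is the difference of the eigenvalues of $h$ in $\OCat_\gamma$. So $G(c)^{[t]}$ is computed in the reduction modulo $p$ of the summand $\OCat_\gamma$ from Lemma \ref{Lem:summand}. For $p\gg0$ the reduction preserves the multiplicities in the radical layers. Therefore $G(c)^{[t]}$ is unitriangular, and
\begin{equation}\label{eq:stratum}
G(c)^{[t]}(1,v)=D_\gamma(v^{-1})^{-1}D_\gamma(v).
\end{equation}

{\it Step 3}. Put $G:=G(c_t-N')$ and $R:=G^{[t]}$. Apply (c) to $\gamma=t+N'$ and $\gamma'=t-N'$. In characteristic $0$, the object $\nabla(\sigma)$ is a finite iterated extension of shifts of the standard objects of $\OCat_{\gamma'}$, and it is dual to them. Both properties survive the reduction modulo $p\gg0$.

By Lemma \ref{Lem:graded_equiv}, the image of $\Delta(\sigma)$ is a graded object with these properties. So its class is $\sum_\tau[\Delta(\tau)](R^{-1})_{\tau\sigma}$, up to a power of $v$. In its first argument the Euler form is antilinear in $z$ and $v$. By (\ref{eq:stratum}), $R^{-1}(z,v^{-1})=R(z,v)$. It follows that
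$$G(c_t+N')=v^aR^\dagger GR^{-1}v^{-a}$$
for some diagonal integer matrix $a$. By (\ref{eq:Gram}), this matrix satisfies (\ref{eq:involution}).

{\it Step 4}. Lemma \ref{Lem:initial} and Steps 1 and 3 show, by induction, that $G(c_t+N')=G_t$. By (\ref{eq:stratum}) and (b), we get $D_t(v)=D_t(v^{-1})G_t^{[t]}(1,v)$. Let $D'$ be another solution over $\Z[v]$ with $D'(0)=1$. Then $D'D_t^{-1}$ is polynomial in $v$, is invariant under $v\mapsto v^{-1}$, and equals $1$ at $v=0$. So $D'=D_t$.\qed

\section{Appendix: an example and stable bases}
Let $W=S_3$, and order the representations as $\mathrm{triv},\h,\mathrm{sgn}$. Then $\kappa=(3,0,-3)$ and $e=6$. Put $b:=v-v^{-1}$. At $t=1/6$ we have $R=1$. At $t=1/3$ we get
$$R=\begin{pmatrix}1&bz&(v^{-2}-1)z^2\\0&1&bz\\0&0&1\end{pmatrix},\qquad D_{1/3}=\begin{pmatrix}1&0&0\\v&1&0\\0&v&1\end{pmatrix}.$$
For $t=1/2$ we need the coefficient of $z^3$ in the entry $(\mathrm{triv},\mathrm{sgn})$. In $G_0$ it equals $v^3-v$. In $G_{1/3}=R^\dagger G_0R^{-1}$ it becomes $v^3-v-b(v^2-1)=b$. So the only nonzero off-diagonal entry of $D_{1/2}$ is $v$, in the position $(\mathrm{sgn},\mathrm{triv})$. Both answers agree with the known ones. Note that the wall at $1/3$ has to be crossed in order to get the right answer at $1/2$.

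In the dictionary of the appendix to \cite{L1}, the modules $\Delta(\tau)$ in characteristic $p$ play the role of the $K$-theoretic stable basis of slope $c/p$, and the matrices $R$ play the role of the changes of this basis across the walls. For $W=S_n$, a relation between these changes and the Leclerc--Thibon involution was proposed by Gorsky and Negu\c{t}, \cite{GN}. We do not use this dictionary. In its terms, Theorem \ref{Thm:char} says that the relation between stable and canonical bases persists for every Weyl group, although in general there is no resolution on which the stable envelopes could live.

\end{document}
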